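\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Mb}{\mathcal{M}_b^+}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Soliton resolution for geodesic equations]{Soliton resolution for geodesic equations of Camassa--Holm type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equation $y_t+uy_x+2u_xy=0$, $u=g*y$, describes geodesics on the diffeomorphism group of the line. Its solitary waves, called pulsons, have the shape of the kernel $g$. For $g=e^{-|x|}$ it is the Camassa--Holm equation, while for other decaying kernels no integrable structure is known. We prove soliton resolution for every kernel such that $-g'$ is positive and log-concave on $(0,\infty)$, and for every initial momentum that is a non-negative finite measure. The solution converges strongly to a train of pulsons, ordered by height, which carries all the energy. This covers the $H^s$ metrics for all real $s\geq1$, hence Camassa--Holm equations of every order, as well as the Gaussian kernel. It confirms for these kernels the behavior observed numerically by Fringer and Holm. The proof rests on a new exact monotonicity formula: for every $\nu$, the self-energy of the rightmost $\nu$ units of momentum never decreases. We also show that smooth data always produce infinitely many pulsons, and we deduce a Liouville property and asymptotic stability.
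\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
We study the large time behavior of the equation
\begin{equation}\label{eq}
y_t+uy_x+2u_xy=0,\qquad u=g*y,\qquad (t,x)\in\R^2,
\end{equation}
where $u$ is the velocity, $y$ is the momentum density and $g$ is an even kernel. Multiplying $g$ by a positive constant only rescales time, so we normalize $g(0)=1$. The equation conserves the total momentum, which we also call the mass, and the energy:
\begin{equation}\label{cons}
M:=\int_\R y(dx),\qquad E:=\iint_{\R^2}g(x-x')\,y(dx)\,y(dx').
\end{equation}
It is invariant under translations and under $(t,x)\mapsto(-t,-x)$.

When $g$ is positive definite, \eqref{eq} is the geodesic equation of the right-invariant metric $E$ on the diffeomorphism group of the line. The basic examples are the normalized Green functions $g_s$ of the operators $(1-\partial_x^2)^s$, for which $E$ is a constant multiple of $\|u\|_{H^s}^2$. The kernel $g_1=e^{-|x|}$ gives the Camassa--Holm (CH) equation \cite{CH}. The kernels $g_s$ with $s>1$ give its higher order and fractional versions \cite{MZ,EK}, and these kernels and the Gaussian are also used in shape analysis \cite{MuMi}.

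For every $g$, equation \eqref{eq} has the traveling waves
\[
y=c\,\delta_{x_0+ct},\qquad u=c\,g(x-x_0-ct),
\]
which Fringer and Holm \cite{FH} named \emph{pulsons}. For CH they are the peakons. Fringer and Holm observed numerically that confined data break up into pulsons which sort themselves by height, in non-integrable cases just as for CH. They conjectured that the pulsons dominate the initial value problem for most kernels and data; see also \cite{HS}. This is a form of the soliton resolution conjecture.

The rigorous results that we know of concern the operator $1-\partial_x^2$. For CH, multi-peakons were solved explicitly in \cite{BSS}. Eckhardt and Teschl \cite{ET} used the isospectral problem to show that solutions whose momentum is a finite measure split into a train of peakons. Without inverse scattering, the theory is local. Orbital stability of the CH peakon was proved in \cite{CS,CM}. Adapting the strategy of Martel and Merle \cite{MM}, Molinet \cite{Mo,Mo2} proved a Liouville property and deduced asymptotic stability of the CH and Degasperis--Procesi peakons for non-negative momentum. The Novikov equation was treated by Palacios \cite{Pa,Pa2} and by Chen, Lian, Wang and Xu \cite{CLWX}. More recently, asymptotic stability has been obtained for smooth CH solitons \cite{CLLW} and for the stationary waves of the $b$-family \cite{WLW}.

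The Liouville theorem of \cite{Pa} is based on a Lyapunov functional, the value of $u$ at the last point of the support of $y$, and it is suggested there that such an argument should apply to a wider class of CH-type equations. That functional is used on localized limits of the solution, and it sees only the leading wave. We find for \eqref{eq} a family of Lyapunov functionals that are defined on the solution itself and see all the waves. This removes the need for both integrability and smallness.

\subsection{Initial data space}
As in \cite{Mo,Pa}, the initial momentum belongs to the cone $\Mb$ of non-negative finite measures on $\R$. We work with the following kernels.

\begin{defn}[Admissible kernel]\label{def_adm}
An even continuous function $g$ with $g(0)=1$ and $g(\pm\infty)=0$ is admissible if, on $(0,\infty)$, the function $\gamma:=-g'$ is positive, $C^1$ and log-concave, and $x\gamma'(x)$ is bounded. We set $g'(0)=\gamma(0)=0$.
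\end{defn}

The Sobolev kernel $g_s$ is admissible for every real $s\geq1$ (Lemma \ref{lem_sob}). So are $\operatorname{sech}x$ and $e^{-|x|^p}$ for $p\geq 1$, by direct inspection. Every admissible kernel belongs to $H^1(\R)$. Every $y_0\in\Mb$ generates a unique global solution, in the Lagrangian sense of Proposition \ref{prop_gwp}. This notion includes classical solutions and multi-pulsons.

\subsection{Main results}
Throughout the paper $g$ is admissible, $y_0\in\Mb$ is not zero, and $(y,u)$ is the corresponding solution. Our main result is the following.

\begin{thm}[Soliton resolution]\label{MT1}
There exist $N\in\{1,2,\dots\}\cup\{\infty\}$, amplitudes $c_1\geq c_2\geq\dots>0$ and $C^1$ functions $x_j(t)$, indexed by $1\le j<N+1$, such that
\begin{equation}\label{sumrule}
\sum_jc_j^2=E,\qquad \sum_jc_j\leq M,
\end{equation}
and, as $t\to+\infty$,
\begin{equation}\label{traj}
\dot x_j(t)\to c_j,\qquad x_j(t)-x_{j+1}(t)\to+\infty,\qquad y(t,\cdot+x_j(t))\rightharpoonup c_j\delta_0 .
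\end{equation}
Moreover, for every $r\in\R$ such that $g\in H^r(\R)$,
\begin{equation}\label{resol}
\lim_{t\to+\infty}\Big\|u(t)-\sum_jc_j\,g\big(\cdot-x_j(t)\big)\Big\|_{H^r(\R)}=0 .
\end{equation}
\end{thm}

Here $\rightharpoonup$ denotes convergence against $C_c(\R)$. The value $r=1$ is always allowed. For $g=g_s$ every $r<2s-\frac12$ is allowed, so the convergence holds in the energy space $H^s$ and no energy is radiated. The limit is taken along all times, and there is no assumption on the size, regularity or decay of $y_0$ beyond $y_0\in\Mb$. To our knowledge, for the kernels $g_s$ with $s>1$ even the asymptotic stability of one pulson was not known.

The key to Theorem \ref{MT1} is a monotonicity formula. Let $X(t,\cdot):(0,M)\to\R$ be the non-increasing function that pushes Lebesgue measure forward to $y(t)$. Thus $X(t,\nu)$ is the point which has mass $\nu$ on its right. The self-energy of that mass is
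\begin{equation}\label{defE}
\cE(t,\nu):=\int_0^\nu\!\!\int_0^\nu g\big(X(t,a)-X(t,b)\big)\,da\,db .
\end{equation}

\begin{thm}[Monotonicity]\label{MT2}
For every $\nu\in[0,M]$ the function $t\mapsto\cE(t,\nu)$ is non-decreasing on $\R$. Moreover, writing $X_i=X(t,\nu_i)$, the non-negative quantity
\begin{equation}\label{defD}
\cD(t):=\int_{0<\nu_4<\nu_3<\nu_2<\nu_1<M}\gamma(X_3-X_1)\big[g(X_4-X_3)-g(X_4-X_2)\big]\,d\nu_1\cdots d\nu_4
\end{equation}
satisfies $\int_\R\cD(t)\,dt\leq \frac12ME$.
\end{thm}

The infinite sum in \eqref{resol} cannot be avoided.

\begin{thm}\label{MT3}
If $N<\infty$, then $\sum_jc_j=M$, and $y_0$ has an atom of mass at least $c_N$ at the minimum of its support. In particular, $N=\infty$ whenever $y_0$ is an integrable function.
\end{thm}

These theorems contain the analogues for \eqref{eq} of the two main statements of \cite{Mo,Pa}.

\begin{cor}\label{cor}
\emph{(i) Liouville property.} Suppose that there is a function $x(t)$ such that
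\[
\lim_{R\to\infty}\ \sup_{t\geq0}\|u(t)\|_{H^1(|x-x(t)|>R)}=0 .
\]
Then $u$ is a single pulson.

\emph{(ii) Asymptotic stability.} Suppose that $E\geq(1-\varepsilon)M^2$ for some $\varepsilon\in(0,1)$. Then $(1-\varepsilon)M\leq c_1\leq M$, and for all $\beta>\varepsilon M$ and $z\in\R$,
\[
\lim_{t\to+\infty}\big\|u(t)-c_1g(\cdot-x_1(t))\big\|_{H^1((-\infty,z)\cup(\beta t,+\infty))}=0 .
\]
If $g=g_s$, then also $\inf_{a\in\R}\|u(t)-Mg(\cdot-a)\|_{H^s}^2\leq C_s\,\varepsilon M^2$ for all $t$.
\end{cor}

The hypothesis of (ii) holds in a neighborhood of $c\delta_0$, $c>0$, for the topology of convergence against bounded continuous functions.

\begin{rem}
By \eqref{traj}, a solution with $y_0\in L^1\cap L^p$, $p>1$, satisfies $\|y(t)\|_{L^p}\to\infty$. Smooth positive geodesics therefore always concentrate their momentum in infinite time. The behavior as $t\to-\infty$ follows by reflection.
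\end{rem}

\begin{rem}
For $g=g_1$, the resolution in Theorem \ref{MT1} is the non-negative case of the result of \cite{ET}, and only our proof is new. For general kernels we do not decide whether the amplitudes are distinct, nor whether $\sum c_j=M$ when $N=\infty$. The proof uses the sign of $y_0$ and both laws \eqref{cons}. It does not apply as it stands to the Novikov equation, where $M$ is not conserved.
\end{rem}

Some ingredients have antecedents. That the momentum ahead of a given particle increases is familiar from repulsive particle systems such as the Toda lattice \cite{Mos}. Theorem \ref{MT2} says that energy overtakes mass, an idea used by Tao \cite{Ta} for the centers of energy and mass in the defocusing generalized KdV equation. The weighted estimate in the proof of Theorem \ref{MT3} is of the type introduced in \cite{MM} and used in \cite{Mo,Pa}.

\subsection{Organization of this paper}
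Section \ref{sec_pre} collects the properties of the kernels and the Cauchy theory. In Section \ref{sec_mon} we prove Theorem \ref{MT2} and its first consequence. Theorem \ref{MT1} is proved in Section \ref{sec_res}, and Theorem \ref{MT3} and Corollary \ref{cor} in Section \ref{sec_inf}. Three technical proofs are left to the appendix.

\section{Preliminaries}\label{sec_pre}

\subsection{Preliminaries and definitions}
We write
\[
\phi(x):=1-g(x)=\int_0^{|x|}\gamma .
\]
An integrable log-concave function on $(0,\infty)$ is bounded and decays exponentially. Hence there are $C,\theta>0$ such that
\begin{equation}\label{decay}
g(x)+|g'(x)|\leq Ce^{-4\theta|x|},\qquad x\in\R .
\end{equation}
Apart from \eqref{decay}, log-concavity enters only through the next inequality.

\begin{lem}\label{lem_K}
For all $d,h\geq0$,
\begin{equation}\label{K}
\phi(d)\,\gamma(h+d)\leq\gamma(d)\big[g(h)-g(h+d)\big].
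\end{equation}
\end{lem}

\begin{proof}
Both sides vanish if $d=0$. If $0<a<d$, concavity of $\log\gamma$ gives $\gamma(a)\gamma(h+d)\leq\gamma(d)\gamma(h+a)$. Integrate over $a\in(0,d)$.
\end{proof}

\begin{lem}\label{lem_sob}
The kernel $g_s$ is admissible for every $s\geq1$.
\end{lem}

\begin{proof}
See the appendix, Section \ref{app_sob}.
\end{proof}

\subsection{Well-posedness}
For a measure $y$, we define $u=g*y$ and $u_x=g'*y$ at every point, with the convention $g'(0)=0$. We solve \eqref{eq} along its characteristics:
\begin{equation}\label{lag}
\begin{gathered}
q_t=u(t,q),\qquad \omega_t=-u_x(t,q)\,\omega,\qquad q(0,\xi)=\xi,\qquad\omega(0,\xi)=1,\\
y(t)=q(t,\cdot)_\#\big(\omega(t,\cdot)\,y_0\big).
\end{gathered}
\end{equation}
Then $y_t+(uy)_x+u_xy=0$ in the sense of distributions. For a classical solution, \eqref{lag} is the usual relation $y(t,q)q_\xi^2=y_0$, with $\omega=1/q_\xi$. For a finite sum of point masses it is the pulson system of \cite{FH}. Let $B(\R)$ be the space of bounded Borel functions with the supremum norm.

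\begin{prop}\label{prop_gwp}
For every $y_0\in\Mb$, system \eqref{lag} has a unique solution such that $(q-\xi,\omega)\in C^1(\R;W^{1,\infty}(\R)\times B(\R))$ and each $q(t,\cdot)$ is increasing and bi-Lipschitz. The mass and the energy are conserved. With $L:=M\sup\gamma$,
\begin{equation}\label{bounds}
0\leq u\leq M,\qquad |u_x|\leq L,\qquad e^{-L|t|}\leq \omega,\ q_\xi\leq e^{L|t|}.
\end{equation}
\end{prop}

\begin{proof}
See the appendix, Section \ref{app_gwp}.
\end{proof}

It is convenient to label the particles by the initial mass on their right. For $\sigma\in(0,M)$ we set
\[
z(t,\sigma):=q(t,X(0,\sigma)),\qquad w(t,\sigma):=\omega(t,X(0,\sigma)),\qquad n(t,\sigma):=\int_0^\sigma w(t,\sigma')\,d\sigma' .
\]
An atom of $y_0$ corresponds to an interval of labels on which $z$ and $w$ are constant. The function $z(t,\cdot)$ is non-increasing, and the sign of $z(t,\sigma)-z(t,\sigma')$ does not depend on $t$. The map $(t,\sigma)\mapsto(t,n(t,\sigma))$ is a locally bi-Lipschitz bijection of $\R\times[0,M]$, and we may take
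\[
X(t,n(t,\sigma))=z(t,\sigma).
\]
Since $g'$ is odd, the interactions among the labels in $(0,\sigma)$ do not change their total mass. Hence, with $\nu=n(t,\sigma)$,
\begin{equation}\label{nt}
n_t(t,\sigma)=\int_0^\nu\!\!\int_\nu^M\gamma\big(X(t,a)-X(t,b)\big)\,db\,da\geq0 .
\end{equation}

\section{A family of Lyapunov functionals}\label{sec_mon}

\subsection{Comments on the method of proof of Theorem \ref{MT2}}
Cut the momentum at a particle. The part on the right evolves under its own velocity field, which preserves its mass and its self-energy, and under the field of the part on the left. The second field does two things. It amplifies the momentum on the right, and it compresses it. Inequality \eqref{K} says that, for any two particles, the compression makes up for the amplification of the one in front. The mass gained is then given back by moving the cut to the right. This discards the rearmost momentum, which is the momentum that contributes most to the spread of the right part. The net result is that the rightmost $\nu$ units of mass become more concentrated.

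\subsection{Proof of Theorem \ref{MT2}}
We often omit the time variable. Define the spread of the rightmost mass $\nu$ by
\[
\cQ(t,\nu):=\nu^2-\cE(t,\nu)=\int_0^\nu\!\!\int_0^\nu\phi\big(X(a)-X(b)\big)\,da\,db .
\]
Then
\begin{equation}\label{defG}
\cQ(t,\nu)=2\int_0^\nu G(t,a)\,da,\qquad G(t,\nu):=\int_0^\nu\phi\big(X(a)-X(\nu)\big)\,da .
\end{equation}
The function $G(t,\cdot)$ is non-decreasing, because both the integrand and the domain increase with $\nu$. Thus $\cQ(t,\cdot)$ is convex.

\medskip
\textbf{Step 1:} We first differentiate along a particle. Fix $\sigma$, let $\nu=n(t,\sigma)$, and put
\[
Q(t,\sigma):=\cQ(t,n(t,\sigma))=\int_0^\sigma\!\!\int_0^\sigma\phi(z_1-z_2)\,w_1w_2\,d\sigma_1d\sigma_2,
\]
where $z_i=z(t,\sigma_i)$ and $w_i=w(t,\sigma_i)$. This function is locally Lipschitz. It is $C^1$ in $t$, since the sign of $z_1-z_2$ is constant. Write $u=u^++u^-$ and $u_x=u_x^++u_x^-$, where $u^+$ is generated by the labels in $(0,\sigma)$ and $u^-$ by those in $(\sigma,M)$. By \eqref{lag}, $Q_t$ is the sum of a contribution of $u^+$ and a contribution of $u^-$.

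The contribution of $u^+$ is zero. Indeed $Q=n^2-\iint g(z_1-z_2)w_1w_2$, and $u^+$ does not contribute to $n_t$. Its contribution to the derivative of the double integral is
\begin{equation}\label{self}
2\iint\big[g'(z_1-z_2)u^+(z_1)-g(z_1-z_2)u_x^+(z_1)\big]w_1w_2=2\int\big[u_x^+u^+-u^+u_x^+\big](z_1)\,w_1=0 .
\end{equation}

To compute the contribution of $u^-$, set for $0<a<\nu$
\[
v(a):=u^-(X(a))=\int_\nu^Mg\big(X(a)-X(b)\big)\,db,\qquad
k(a):=-u_x^-(X(a))=\int_\nu^M\gamma\big(X(a)-X(b)\big)\,db .
\]
Under $u^-$, the particle at $X(a)$ moves with speed $v(a)$ and its weight grows at the rate $k(a)$. Therefore, with $d=X(a')-X(a)\geq0$,
\[
Q_t=2\iint_{0<a'<a<\nu}\Big[\phi(d)\big(k(a)+k(a')\big)-\gamma(d)\big(v(a)-v(a')\big)\Big]\,da'\,da .
\]
Apply \eqref{K} with $h=X(a)-X(b)\geq 0$ and integrate over $b\in(\nu,M)$. This gives
\[
\phi(d)\,k(a')\leq\gamma(d)\big(v(a)-v(a')\big).
\]
Only the term $\phi(d)k(a)$ is left, and so
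\begin{equation}\label{Qt}
Q_t\leq2\int_0^\nu k(a)\,G(t,a)\,da .
\end{equation}

\medskip
\textbf{Step 2:} We now return to a fixed mass. The function $\cQ$ is locally Lipschitz, since $Q$ is and the change of variables is bi-Lipschitz. At almost every point the chain rule gives $Q_t=\partial_t\cQ+2G(t,\nu)\,n_t$, and $n_t=\int_0^\nu k$ by \eqref{nt}. Together with \eqref{Qt}, this yields
\begin{equation}\label{main}
\partial_t\cE(t,\nu)=-\partial_t\cQ(t,\nu)\geq2\int_0^\nu k(a)\big[G(t,\nu)-G(t,a)\big]\,da\geq0\quad\text{a.e.}
\end{equation}
Hence $\cE(\cdot,\nu)$ is non-decreasing for almost every $\nu$, and by continuity for every $\nu$.

For $a<\nu$ we have
\[
G(t,\nu)-G(t,a)\geq\int_0^a\Big[g\big(X(a')-X(a)\big)-g\big(X(a')-X(\nu)\big)\Big]\,da' .
\]
Insert this in \eqref{main} and integrate in $\nu$. With $(\nu_1,\nu_2,\nu_3,\nu_4)=(b,\nu,a,a')$ we obtain
\[
\frac{d}{dt}\int_0^M\cE(t,\nu)\,d\nu\geq2\cD(t)\quad\text{for a.e. }t.
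\]
Since $0\leq\cE\leq E$, the bound on $\int\cD$ follows. \qed

\subsection{Interactions die out}
The next statement plays the role of the Liouville theorems of \cite{Mo,Pa}. It holds for the solution itself and requires no localization.

\begin{prop}\label{prop_int}
For all $0<r<R$,
\[
\lim_{t\to+\infty}\big(y(t)\otimes y(t)\big)\big(\{(x,x'):\ r\leq|x-x'|\leq R\}\big)=0 .
\]
Consequently, if $F:[0,\infty)\to\R$ is bounded and continuous with $F(0)=F(\infty)=0$, then
\begin{equation}\label{F}
\lim_{t\to+\infty}\int_0^M\!\!\int_0^MF\big(|X(t,a)-X(t,b)|\big)\,da\,db=0 .
\end{equation}
\end{prop}

\begin{proof}
Suppose that this measure is at least $\eta>0$ along a sequence $t_m\to+\infty$. Partition $\R$ into cells of length $r/8$, and let $\mu_i$ be their masses at time $t_m$. Call two cells partners if they contain points at a distance in $[r,R]$. Each cell has a bounded number of partners, and $\mu_i\mu_j\leq(\mu_i+\mu_j)\min(\mu_i,\mu_j)$. Hence some two partners both have mass at least $\delta$, where $\delta>0$ does not depend on $m$.

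Choose $\tau>0$ with $M\tau\leq r/8$ and $L\tau\leq\log2$. By \eqref{lag} and \eqref{bounds}, during $[t_m,t_m+\tau]$ each particle moves by at most $r/8$ and keeps at least half of its weight. At every such time there are thus two intervals $J<J'$, each of mass at least $\delta/2$, which are at distance at least $r/2$ and lie in an interval of length $2R$.

Restrict \eqref{defD} to $X_1,X_2\in J$ and $X_3,X_4\in J'$. This set of $(\nu_1,\dots,\nu_4)$ has measure at least $\frac14(\delta/2)^4$. Let $\gamma_*=\min_{[r/4,2R]}\gamma>0$. On this set $\gamma(X_3-X_1)\geq\gamma_*$. The bracket in \eqref{defD} is the integral of $\gamma$ over a subinterval of $[0,2R]$ of length at least $r/2$, so it is at least $r\gamma_*/4$. Thus $\cD$ is bounded below by a positive constant on every interval $[t_m,t_m+\tau]$, which contradicts Theorem \ref{MT2}.

Finally, \eqref{F} follows because $|F|$ is uniformly small outside $[r,R]$ when $r$ is small and $R$ is large.
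\end{proof}

\section{Proof of Theorem \ref{MT1}}\label{sec_res}

\subsection{Comments on the proof of Theorem \ref{MT1}}
By Proposition \ref{prop_int}, at large times two units of mass are either very close or very far apart. So the solution looks like a sum of pulsons at each large time, but the amplitudes could still drift. This is excluded by the convergence of $\cE(t,\nu)$ for every $\nu$, which fixes once and for all which units of mass stay together. The resulting clusters are intervals in the variable $\nu$, and their lengths are the amplitudes. We then show that each cluster moves with a speed equal to its mass, which forces the ordering.

\subsection{Study of the clusters}

\begin{lem}\label{lem_cl}
There is an at most countable family of disjoint open intervals $I_j\subset(0,M)$ such that, as $t\to+\infty$,
\begin{align}
X(t,a)-X(t,b)&\to0&&\text{whenever $a,b$ belong to the same }I_j,\label{near}\\
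|X(t,a)-X(t,b)|&\to\infty&&\text{for almost every }(a,b)\notin\textstyle\bigcup_jI_j\times I_j.\label{far}
\end{align}
\end{lem}

\begin{proof}
On the triangle $\Delta=\{0<a<b<M\}$ set $K_t(a,b)=g(X(t,a)-X(t,b))\in(0,1]$. This function is non-decreasing in $a$ and non-increasing in $b$. By \eqref{F},
\begin{equation}\label{01}
\iint_\Delta K_t(1-K_t)\to0 .
\end{equation}

\textbf{Step 1:} We claim that $K_t$ converges in $L^1(\Delta)$ to an indicator function. By Theorem \ref{MT2}, the convex functions $\cQ(t,\cdot)$ converge pointwise as $t\to+\infty$. Their derivatives then converge almost everywhere. By \eqref{defG}, $G(t,b)\to G_\infty(b)$ for almost every $b$ and some function $G_\infty$.

Fix $b$. The set $J=\{a\in(0,b):K_t(a,b)>\frac12\}$ is empty or is an interval ending at $b$, and $|K_t-\mathbf 1_J|\leq2K_t(1-K_t)$. Also $\int_0^bK_t\,da=b-G(t,b)$. Hence $|J|$ differs from $b-G(t,b)$ by at most $2\int_0^bK_t(1-K_t)\,da$, and
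\[
\int_0^b\big|K_t(a,b)-\mathbf 1_{\{a>G(t,b)\}}\big|\,da\leq4\int_0^bK_t(1-K_t)\,da .
\]
Integrating in $b$ and using \eqref{01}, we get $K_t\to\mathbf 1_S$ in $L^1(\Delta)$, where $S=\{(a,b)\in\Delta:a>G_\infty(b)\}$.

\textbf{Step 2:} We pass to pointwise convergence. Let $(a,b)\in\Delta$ be a density point of $S$. The set of $(a',b')\in S$ with $a'<a$ and $b'>b$ has positive measure, and on it $K_t(a',b')\leq K_t(a,b)$. Averaging over this set gives $K_t(a,b)\to1$, that is, $X(t,a)-X(t,b)\to0$.

If $(a,b)$ is a density point of $\Delta\setminus S$, we average instead over the points $(a',b')\notin S$ with $a<a'<b'<b$. This gives $K_t(a,b)\to0$, that is, $X(t,a)-X(t,b)\to\infty$.

So for almost every pair the distance tends to $0$ or to $\infty$. Convergence of the distance to $0$ is an equivalence relation on $(0,M)$, and its classes are intervals because $X(t,\cdot)$ is monotone. We take for the $I_j$ the interiors of the classes of positive length.
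\end{proof}

Define $c(\nu)=|I_j|$ for $\nu\in I_j$, and $c(\nu)=0$ elsewhere. By Lemma \ref{lem_cl} and dominated convergence,
\begin{equation}\label{uc}
u(t,X(t,\nu))=\int_0^Mg\big(X(t,\nu)-X(t,b)\big)\,db\longrightarrow c(\nu)\quad\text{in }L^1(0,M).
\end{equation}

\begin{lem}\label{lem_speed}
For every $\chi\in C_c^1(0,M)$, the function $t\mapsto\int\chi(\nu) X(t,\nu)\,d\nu$ is $C^1$, and
\[
\lim_{t\to+\infty}\frac{d}{dt}\int_0^M\chi(\nu)X(t,\nu)\,d\nu=\int_0^M\chi(\nu)c(\nu)\,d\nu .
\]
\end{lem}

\begin{proof}
We have $\int\chi X\,d\nu=\int\chi(n)\,z\,w\,d\sigma$. Locally in time the integrand is supported in a compact set of labels, on which $z$ is bounded, so this function is $C^1$. Since $w=n_\sigma$, we have $\partial_t(\chi(n)w)=\partial_\sigma(\chi(n)n_t)$. An integration by parts gives
\[
\frac{d}{dt}\int\chi X\,d\nu=\int\chi(\nu)\,u(t,X(t,\nu))\,d\nu+\int\chi(n)\,n_t\,d(-z),
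\]
where $d(-z)$ is the non-negative Stieltjes measure in $\sigma$. The first term converges to $\int\chi c$ by \eqref{uc}. By \eqref{nt} and Fubini's theorem, the second is bounded in absolute value by
\[
\|\chi\|_\infty\iint_\Delta\big(X(a)-X(b)\big)\,\gamma\big(X(a)-X(b)\big)\,da\,db .
\]
This tends to $0$ by \eqref{F} with $F(x)=x\gamma(x)$.
\end{proof}

\subsection{Proof of Theorem \ref{MT1}}
\textbf{Step 1:} We order the clusters. By Lemma \ref{lem_speed}, $X(t,\cdot)/t\to c$ in the sense of distributions. These functions are non-increasing. Hence $c$ is non-increasing after modification on a null set, and
\begin{equation}\label{speed}
X(t,\nu)/t\to c(\nu)\quad\text{for almost every }\nu .
\end{equation}
Only finitely many $I_j$ have length above any given positive number. Since $c$ is non-increasing, the intervals can therefore be numbered so that
\[
I_j=(\nu_{j-1},\nu_j),\qquad\nu_0=0,\qquad c_j:=|I_j|\ \text{ is non-increasing in }j .
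\]
Let $N$ be their number. Up to a countable set, the rest of $(0,M)$ is the possibly empty interval
\[
Z:=\Big(\sum_jc_j,\ M\Big).
\]
Integrating \eqref{uc} gives $E=\int c=\sum c_j^2$. This proves \eqref{sumrule}, and $N\geq1$ because $E>0$.

\medskip
\textbf{Step 2:} We define the trajectories. Choose $0\leq\chi_j\in C_c^1(I_j)$ with $\int\chi_j=1$, and set $x_j(t)=\int\chi_j(\nu)X(t,\nu)\,d\nu$. Lemma \ref{lem_speed} gives $\dot x_j\to c_j$. By monotonicity, \eqref{near} is uniform on compact subsets of $I_j\times I_j$. Hence
\begin{equation}\label{near2}
X(t,a)-x_j(t)\to0\quad\text{for every }a\in I_j .
\end{equation}
By \eqref{far} and Fubini's theorem, $|X(t,a)-x_j(t)|\to\infty$ for almost every $a\notin I_j$. These two facts give the remaining assertions of \eqref{traj}.

\medskip
\textbf{Step 3:} We prove the strong convergence. Let $g\in H^r$. Since $u(t)=\int_0^Mg(\cdot-X(t,a))\,da$,
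\[
u(t)-\sum_jc_jg(\cdot-x_j)=\sum_j\int_{I_j}\big[g(\cdot-X(t,a))-g(\cdot-x_j)\big]\,da+\int_Zg(\cdot-X(t,a))\,da .
\]
Translations are isometric and strongly continuous on $H^r$. So the sum on the right tends to $0$ in $H^r$, by \eqref{near2} and dominated convergence on $(0,M)$. The squared norm of the last term is
\[
\iint_{Z\times Z}\Gamma\big(X(t,a)-X(t,b)\big)\,da\,db,\qquad \Gamma(x):=\langle g(\cdot-x),g\rangle_{H^r}.
\]
The function $\Gamma$ is the Fourier transform of an integrable function, so it is bounded and vanishes at infinity. By \eqref{far}, the double integral tends to $0$. This proves \eqref{resol}. \qed

\section{Proof of Theorem \ref{MT3} and Corollary \ref{cor}}\label{sec_inf}

With $\theta$ as in \eqref{decay}, set
\[
\Psi(x):=\tfrac12\big(1+\tanh(\theta x/2)\big),\qquad \widetilde u:=e^{-2\theta|\cdot|}*y,\qquad W_\beta(t):=\int\Psi(x-\beta t)\,u(t,x)\,y(t,dx).
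\]
Thus $W_\beta$ measures the energy to the right of the line $x=\beta t$.

\begin{lem}[Almost monotonicity of the energy on the right]\label{lem_am}
Let $\beta>0$, and assume that $\sup_{x\leq3\beta t/2}\widetilde u(t,x)\to0$ as $t\to+\infty$. Then $W_\beta'(t)\leq Ce^{-\theta\beta t/2}$ for all large $t$.
\end{lem}

\begin{proof}
See the appendix, Section \ref{app_am}.
\end{proof}

\subsection{Proof of Theorem \ref{MT3}}
Assume that $N<\infty$, and take $\beta=c_N/2$.

\medskip
\textbf{Step 1:} We show that $Z$ is empty. We first check the hypothesis of Lemma \ref{lem_am}. For $a\in I_j$ we have $X(t,a)/t\to c_j\geq2\beta$. By dominated convergence, the contribution of the clusters to $\widetilde u$ tends to $0$ uniformly on $x\leq3\beta t/2$. The contribution of $Z$ satisfies, by the triangle inequality and \eqref{far},
\[
\sup_x\Big(\int_Ze^{-2\theta|x-X(t,a)|}\,da\Big)^2\leq\iint_{Z\times Z}e^{-2\theta|X(t,a)-X(t,b)|}\,da\,db\to0 .
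\]
So the lemma applies. Next,
\[
E-W_\beta(t)=\int_0^M\big(1-\Psi(X(t,\nu)-\beta t)\big)\,u(t,X(t,\nu))\,d\nu\to0,
\]
because the first factor tends to $0$ on the clusters, and the second tends to $0$ in $L^1(Z)$ by \eqref{uc}. Therefore
\begin{equation}\label{expo}
E-W_\beta(t)=\int_t^\infty W_\beta'\leq Ce^{-\theta\beta t/2}\quad\text{for large }t.
\end{equation}

Suppose that $|Z|>0$. By \eqref{speed}, the interval $[-\beta t,\beta t]$ has mass at least $|Z|/2$ for large $t$, and $1-\Psi(x-\beta t)\geq\frac12$ there. Divide it into at most $2\beta t+1$ cells of length at most one, with masses $\mu_i$. On the $i$-th cell $u\geq g(1)\mu_i$. By the Cauchy--Schwarz inequality,
\[
E-W_\beta(t)\geq\frac{g(1)}2\sum_i\mu_i^2\geq\frac{g(1)\,|Z|^2}{8(2\beta t+1)} .
\]
This contradicts \eqref{expo}. Hence $\sum c_j=M$ and $I_N=(M-c_N,M)$.

\medskip
\textbf{Step 2:} Apply Theorem \ref{MT2} to the solution obtained by the reflection $(t,x)\mapsto(-t,-x)$. It shows that the self-energy of the leftmost mass $c_N$,
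\[
\cE_-(t):=\iint_{I_N\times I_N}g\big(X(t,a)-X(t,b)\big)\,da\,db,
\]
is non-increasing in $t$. By \eqref{near} it tends to $c_N^2$, so $\cE_-(0)\geq c_N^2$. Since $g<1$ away from the origin, $X(0,\cdot)$ must be constant on $I_N$. This is the required atom. \qed

\subsection{Proof of Corollary \ref{cor}}
(i) If $N\geq2$, then by \eqref{traj} the $L^2$ norm of $u(t)$ stays bounded below near each of the two points $x_1(t)$ and $x_2(t)$, whose distance tends to infinity. This contradicts the localization. So $N=1$. Theorem \ref{MT3} gives $c_1=M$ and shows that $y_0$ is a point mass.

(ii) By \eqref{sumrule}, $E\leq c_1M$. Hence $c_1\geq(1-\varepsilon)M$ and $\sum_{j\geq2}c_j\leq\varepsilon M<\beta$. For $j\geq2$ we thus have $x_j(t)\to+\infty$ and $x_j(t)-\beta t\to-\infty$. So the $H^1$ norm of $g(\cdot-x_j(t))$ on $(-\infty,z)\cup(\beta t,+\infty)$ tends to $0$. The limit in (ii) follows from \eqref{resol} and the summability of $(c_j)$.

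The last assertion is the usual consequence of \eqref{cons}; compare \cite{CM}. Choose $a$ with $u(t,a)\geq E/M$. The energy of the signed measure $y(t)-M\delta_a$ is
\[
E-2Mu(t,a)+M^2\leq M^2-E\leq\varepsilon M^2 .
\]
For $g=g_s$ it is a constant multiple of $\|u(t)-Mg(\cdot-a)\|_{H^s}^2$. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem_sob}}\label{app_sob}
The case $s=1$ is immediate, so let $s>1$. For $x>0$, $g_s$ is a positive multiple of $x^{s-1/2}K_{s-1/2}(x)$, where $K_\mu$ is the modified Bessel function. We use the formulas \cite[10.29.4 and 10.32.8]{DLMF}
\[
(x^\mu K_\mu)'=-x^\mu K_{\mu-1},\qquad K_\mu(x)=C_\mu\, x^\mu\int_1^\infty e^{-xt}(t^2-1)^{\mu-1/2}\,dt\quad(\mu>-\tfrac12).
\]
The substitution $t=1+\tau/x$ gives
\[
\gamma(x)=C e^{-x}\int_0^\infty e^{-\tau}\tau^{s-2}\,x(2x+\tau)^{s-2}\,d\tau>0 .
\]
If $s\geq2$, the integrand is log-concave in $(x,\tau)$. The integral is then log-concave in $x$ by Pr\'ekopa's theorem \cite{Pr}, which states that marginals of log-concave functions are log-concave. If $1<s<2$, then
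\[
\partial_x^2\big[x(2x+\tau)^{s-2}\big]=4(s-2)(2x+\tau)^{s-4}\big((s-1)x+\tau\big)<0 .
\]
The integral is then concave and positive, hence log-concave. In both cases $\gamma$ is log-concave.

Differentiating under the integral gives $|x\gamma'(x)|\leq(1+|s-2|+x)\gamma(x)$. This is bounded, since $\gamma$ is integrable and log-concave. \qed

\subsection{Proof of Proposition \ref{prop_gwp}}\label{app_gwp}
We view \eqref{lag} as an ordinary differential equation on the open subset of $W^{1,\infty}(\R)\times B(\R)$ where $\operatorname{ess\,inf}q_\xi>0$. Its right-hand side is built from
\[
u\circ q=\int g\big(q(\cdot)-q(\xi')\big)\,\omega(\xi')\,y_0(d\xi'),\qquad
u_x\circ q=\int g'\big(q(\cdot)-q(\xi')\big)\,\omega(\xi')\,y_0(d\xi').
\]
Suppose that $q_\xi,\widetilde q_\xi\geq\lambda>0$ and $\xi>\xi'$. Put $d=q(\xi)-q(\xi')$ and $\widetilde d=\widetilde q(\xi)-\widetilde q(\xi')$. Since $x\gamma'(x)$ is bounded,
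\[
|\gamma(d)-\gamma(\widetilde d)|\leq C\,|\log(d/\widetilde d)|\leq C\lambda^{-1}\|q_\xi-\widetilde q_\xi\|_{L^\infty}.
\]
Thus $(q,\omega)\mapsto u_x\circ q$ is locally Lipschitz with values in $B(\R)$. Since $g$ is Lipschitz and $(u\circ q)_\xi=(u_x\circ q)q_\xi$ almost everywhere, the map $(q,\omega)\mapsto u\circ q$ is locally Lipschitz with values in $W^{1,\infty}$. The Cauchy--Lipschitz theorem gives a unique maximal solution, and $\omega>0$.

The mass is conserved because $g'$ is odd. This gives the first two bounds in \eqref{bounds}, and the others follow by Gronwall's lemma. On bounded time intervals the solution therefore stays in a set where the vector field is bounded and uniformly Lipschitz, so it is global. Conservation of $E$ is the computation \eqref{self}, applied to all the labels. \qed

\subsection{Proof of Lemma \ref{lem_am}}\label{app_am}
We write $\Psi(x)$ for $\Psi(x-\beta t)$. Differentiating $W_\beta=\iint\Psi(x)g(x-x')\,y(dx)y(dx')$ by means of \eqref{lag}, we find
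\[
W_\beta'=\int\Psi'\,(u-\beta)\,u\,y(dx)-\iint\Psi(x)\big[g'(x-x')u(x')+g(x-x')u_x(x')\big]\,y(dx)y(dx').
\]
Here the terms containing $u(x)$ and $u_x(x)$ in the double integral have cancelled as in \eqref{self}. For the same reason, the remaining double integral vanishes if $\Psi(x)$ is replaced by $\Psi(x')$. We may thus replace $\Psi(x)$ in it by $\Psi(x)-\Psi(x')$.

Since $|\Psi''|\leq\theta\Psi'$, we have
\[
\Psi'(x)\leq e^{\theta|x-x'|}\Psi'(x'),\qquad |\Psi(x)-\Psi(x')|\leq|x-x'|\,e^{\theta|x-x'|}\Psi'(x').
\]
By \eqref{decay}, $u+|u_x|\leq C\widetilde u$, and it follows that
\begin{equation}\label{Wp}
W_\beta'\leq-\beta\int\Psi'u\,y(dx)+C\int\Psi'\widetilde u^{\,2}\,y(dx).
\end{equation}
Let $\mu_i=y([i,i+1))$ and $\psi_i=\Psi'(i)$. Using $2\mu_i\mu_j\leq\mu_i^2+\mu_j^2$, $\psi_i\leq e^{\theta|i-j|}\psi_j$, and $u\geq g(1)\mu_i$ on $[i,i+1)$, we obtain
\[
\int\Psi'\widetilde u\,y(dx)\leq C\sum_{i,j}\psi_ie^{-2\theta|i-j|}\mu_i\mu_j\leq C\sum_i\psi_i\mu_i^2\leq C\int\Psi'u\,y(dx).
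\]
By the hypothesis on $\widetilde u$, for large $t$ the part $x\leq3\beta t/2$ of the last integral in \eqref{Wp} is absorbed by the negative term. On $x>3\beta t/2$ we have $\Psi'\leq Ce^{-\theta\beta t/2}$ and $\widetilde u\leq M$. The lemma follows. \qed

\end{document}
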